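\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\hi}{{\hat\imath}}
\newcommand{\hj}{{\hat\jmath}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Essential normality and symmetric circuits]{Essential normality and the spectral gap of symmetric random circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
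We study random quantum circuits on $n$ sites whose gates commute with an arbitrary compact on-site symmetry group. We prove that the spectral gap is at least an inverse polynomial in $n$, uniformly over all moments, so that these circuits generate symmetric unitary designs efficiently. We also show that, for all-to-all circuits, the first moment determines the exact exponent for every higher moment. The proof decomposes an algebraic variety attached to each moment and transfers an essential normality estimate from the components to their union. As applications, the gap has order $n^{-2}$ for $SU(q)$ and $n^{-1}$ for every finite group, and every positive integer occurs as an exponent.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the speed at which a random quantum circuit with a conservation law approaches the uniform distribution. The question is usually studied for one symmetry group at a time. Here we treat all compact groups together, by relating it to the essential normality of homogeneous varieties.

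Fix $q\ge2$, let $\cH=\C^q$, and let $G$ be a closed subgroup of $U(q)$. Put $W=\cH^{\otimes n}$. The commutant of $\{g^{\otimes n}:g\in G\}$ is an algebra
\[
\cB_n\cong\bigoplus_\mu\End(M_\mu),\qquad D_\mu=\dim M_\mu ,
\]
where $\mu$ runs over the irreducible representations of $G$ in $W$. We call the $\mu$ \emph{sectors}. Let $\cU_n$ be the unitary group of $\cB_n$, and let $\cS_n=\prod_\mu SU(M_\mu)$ be its commutator subgroup. For $A\subseteq[n]=\{1,\dots,n\}$, the subscript $A$ denotes the corresponding object acting on the sites in $A$. We write $\hi=[n]\setminus\{i\}$.

Fix $r\ge2$. A \emph{gate} is an element of $\cU_e$ with $|e|=r$. The gates generate a closed connected group $\cG_n\subseteq\cU_n$, which contains the permutations of the sites. In general $\cG_n\neq\cU_n$, because some relative phases between sectors are missing \cite{Mar}. We call $r$ \emph{admissible} if, for all $n\ge r$, the group $\cG_n$ contains $\cS_n$ and spans $\cB_n$. Every sufficiently large $r$ is admissible (Proposition \ref{prop:adm}). For $G=SU(q)$, every $r\geq 3$ is admissible by \cite{HLM} and Schur--Weyl duality.

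The \emph{random circuit} $U_t$ is a product of $t$ independent gates, each obtained by choosing $e$ uniformly and then choosing a Haar random element of $\cU_e$. In a unitary representation $\rho$ of $\cG_n$, let $P^A$ be the projection onto the vectors fixed by $\cG_A$. Then $\mathbb E\rho(U_t)=(1-H)^t$, where
\[
H=\binom nr^{-1}\sum_{|e|=r}(1-P^e).
\]
The \emph{gap of the $k$-th moment}, $\Delta_k(n)$, is the least nonzero eigenvalue of $H$ on $W^{k,k}=W^{\otimes k}\otimes\overline W{}^{\otimes k}$. Let $\Delta_\infty(n)$ be the infimum of the eigenvalues of $H$ over all nontrivial irreducible representations of $\cG_n$. Thus $\Delta_1\ge\Delta_2\ge\dots\ge\Delta_\infty$. The gap $\Delta_k$ controls the number of gates needed to form an approximate $k$-design, that is, to reproduce the $k$-th moments of Haar measure. The problem we address is the following.

\begin{problem}[Efficiency of symmetric random circuits]\label{prob}
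Let $r$ be admissible for $G$. Is $\Delta_k(n)$ bounded below by an inverse polynomial in $n$ and $k$? If so, what is its order?
\end{problem}

Without symmetry, the first question was answered by Brand\~ao, Harrow and Horodecki \cite{BHH}. The dependence on $k$ was removed in \cite{CHH}, and Baer and Haah \cite{BH} obtained the optimal order $1/n$. For $U(1)$ and $SU(q)$, the problem is raised in \cite{KL,LZLJL,HFCL}. The moments that can be reached at infinite depth are determined in \cite{LHM,MSSY}. Li, Zheng and Liu \cite{LZL} constructed particular circuits with these two symmetries that form $2$-designs in polynomial time. For qubits, Yada \cite{Yad} has recently found that design formation under $U(1)$ has a bottleneck slower than charge transport, and Liang and Zhu \cite{LZ} have obtained a diffusive gap for the eSWAP chain. As far as we know, Problem \ref{prob} has remained open for $SU(q)$ with $q,k\ge3$, and for general $G$ even when $k=2$.

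Our method comes from a paper of Kennedy and Shalit \cite{KS} on the Arveson--Douglas conjecture. For a homogeneous variety $V$, they consider the spaces
\[
V^n=\operatorname{span}\{X^{\otimes n}:X\in V\}.
\]
They show that essential normality passes from varieties $V_\alpha$ to their union when the spaces $\bigoplus_nV_\alpha^n$ have a closed sum, and they obtain closed sums from the near orthogonality of high tensor powers. Related arguments appear in \cite{Arv,Ken,Har}. From now on, $V\subseteq\End(\cH)$ is the Zariski closure of $\C G$. The vectors fixed by $\cU_n$ in $W^{1,1}=\End(\cH)^{\otimes n}$ form the space $V^n$. Those in $W^{k,k}$ arise in the same way from a union of $k!$ varieties, each built from $k$ copies of $V$.

In Section \ref{sec:gates}, we show that this union has the closed sum property for every $G$, and we collect the facts about sectors that we need.

In Section \ref{sec:low}, we transfer an essential normality estimate from $V$ to the union. The outcome depends on one feature of $G$. A \emph{charge} is a self-adjoint matrix $Q$ with $\exp(i\theta Q)\in G$ for all real $\theta$, and we say that $G$ \emph{has a vacuum} if the least eigenvalue of some charge is simple.

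In Section \ref{sec:high}, we pass to arbitrary representations and prove the main result, Theorem \ref{thm:main}. It states that $\Delta_1(n)\ge cn^{-m}$ for some $m\geq1$, and that any such bound implies
\[
\Delta_\infty(n)\ge c'n^{-\kappa},\qquad
\kappa=\begin{cases}\max\{m,2\}&\text{if $G$ has a vacuum,}\\ m&\text{otherwise.}\end{cases}
\]
If the first bound is sharp, then $\Delta_k(n)\asymp n^{-\kappa}$ for all $k\ge2$. This answers the first question of Problem \ref{prob} for every $G$, and reduces the second to $k=1$. We do not give a formula for the best $m$ for a general $G$.

In Section \ref{sec:app}, we deduce the design property and find the exact order of the gap for $SU(q)$, for finite groups, and for a family realizing every integer exponent $m\geq2$. We also prove the diffusive gap conjectured in \cite{HFCL} for lattices whose sites carry a charged qubit and a neutral qudit.

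Throughout, $c$ and $C$ are positive constants that do not depend on $n$, on $k$, or on the representation. After Proposition \ref{prop:adm}, $r$ is admissible and $n$ is sufficiently large in terms of $G$ and $r$.

\section{Symmetric gates and homogeneous varieties}\label{sec:gates}

\subsection{Closed sums}

The first lemma is the inequality used in \cite{KS} for varieties with disjoint spans.

\begin{lem}\label{lem:orth}
Let $Q_\alpha$ be finitely many projections with $\sum_{\beta\ne\alpha}\|Q_\alpha Q_\beta\|\le\eps$ for every $\alpha$, and let $Q$ be the projection onto the sum of their ranges. Then $(1-\eps)Q\le\sum_\alpha Q_\alpha\le(1+\eps)Q$.
\end{lem}

\begin{proof}
The addition map $T$ on $\bigoplus_\alpha\ran Q_\alpha$ satisfies $\|T^*T-1\|\le\eps$ and $TT^*=\sum_\alpha Q_\alpha$.
\end{proof}

A \emph{leg space} is a tensor product of factors $M_\mu$, called \emph{kets}, and factors $\overline M_\nu$, called \emph{bras}. Both kinds of factor are called \emph{legs}. The space $W^{k,k}$ is a direct sum of leg spaces with $k$ kets and $k$ bras. Decomposing every leg into irreducible $\cB_A$-modules splits a leg space into \emph{$A$-blocks}.

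Let $\Pi^A$ be the Haar average of the action of $\cU_A$. For a ket $a$ and a bra $b$, let $p^A_{ab}$ be the Haar average of $\cU_A$ acting on these two legs only. On an $A$-block, $p^A_{ab}$ vanishes unless the two legs are $M_\lambda$ and $\overline M_\lambda$ for the same $\lambda$. In that case it projects them onto the identity in $M_\lambda\otimes\overline M_\lambda=\End(M_\lambda)$. For a bijection $\sigma$ from kets to bras, put $p_\sigma^A=\prod_ap^A_{a\sigma(a)}$. We omit the superscript when $A=[n]$.

\begin{lem}\label{lem:closed}
On a leg space with $l$ kets and $l$ bras,
\[
\ran\Pi^A=\sum_\sigma\ran p^A_\sigma\qquad\text{and}\qquad\sum_\sigma p_\sigma^A\ge3^{-l}\Pi^A .
\]
Hence each $x\in\ran\Pi^A$ is a sum of vectors $x_\sigma\in\ran p^A_\sigma$ with $\sum\|x_\sigma\|^2\le3^l\|x\|^2$.
\end{lem}

\begin{proof}
Work in one $A$-block. All the projections vanish unless each sector occurs equally often as a ket and as a bra. In the remaining case, the nonzero $p^A_\sigma$ project onto permutation operators, and these span $\ran\Pi^A$ by Schur--Weyl duality. The nonzero spectrum of $\sum p^A_\sigma$ is that of their normalized Gram matrix, which is a tensor product over the sectors.

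A sector of dimension $D$ with $s$ kets contributes the matrix $(D^{\#(\sigma^{-1}\tau)-s})$, where $\#$ counts cycles. Its nonzero eigenvalues are $\prod_{(i,j)\in\pi}(1+(j-i)/D)$, for Young diagrams $\pi$ with $s$ boxes and at most $D$ rows (see \cite{CS}). A column of height $u\le D$ contributes at least $\prod_{i<u}(1-i/u)=u!/u^u\ge3^{-u}$. This proves the inequality. Finally, take $x_\sigma=p_\sigma^A(\sum_\tau p^A_\tau)^{-1}x$.
\end{proof}

By the double commutant theorem, $\ran p=V^n$ on $W^{1,1}$. Lemma \ref{lem:closed} therefore says that the $\cU_n$-fixed vectors in $W^{k,k}=\End(\cH^{\otimes k})^{\otimes n}$ form the space $V_{(k)}^n$, where
\[
V_{(k)}=\bigcup_{\sigma\in S_k}V_\sigma,\qquad V_\sigma=\{(X_1\otimes\dots\otimes X_k)\sigma:X_a\in V\},
\]
and that the spaces $\bigoplus_nV_\sigma^n$ have a closed sum. The next proof uses the second moment to detect generation, as in \cite{ZZ}.

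\begin{prop}\label{prop:adm}
Every sufficiently large $r$ is admissible.
\end{prop}

\begin{proof}
Suppose that the ideal of $V_{(2)}$ is generated in degrees at most $r$. A vector of $W^{2,2}$ fixed by $\cG_n$ is symmetric in the sites, and lies in $V_{(2)}^r\otimes\End(\cH^{\otimes2})^{\otimes(n-r)}$. It is therefore annihilated by the degree $n$ part of the ideal, so it lies in $V^n_{(2)}$. Thus $\cG_n$ and $\cU_n$ have the same fixed vectors in $W^{2,2}$, and hence in $W^{1,1}$. The latter shows that $\cG_n$ spans $\cB_n$.

The projection of $\End(W)$ onto the complexified Lie algebra of $\cG_n$ is a fixed vector in $W^{2,2}$. So this Lie algebra is a Lie ideal of $\cB_n$. It acts irreducibly on each $M_\mu$, and hence contains each $\mathfrak{sl}(M_\mu)$.
\end{proof}

\subsection{The sizes of the sectors}

Write $[\mu:\lambda]$ for the multiplicity of the $\cB_{n-1}$-module $M_\lambda$ in $M_\mu$. If it is positive, we call $\lambda$ a \emph{constituent} of $\mu$. Part (4) below is a simple case of the phenomenon studied in \cite{HFCL,LHM,MSSY}.

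\begin{lem}\label{lem:sectors}
There are integers $n_1,h\geq1$ such that the following hold for $n\ge n_1$.
\begin{enumerate}
\item Every sector has $D_\mu=1$ or $D_\mu\ge n-1$. Restriction is a bijection from the one-dimensional sectors of $\cB_{n+1}$ to those of $\cB_n$.
\item If $G$ has no vacuum, then $D_\mu\ge2^{\lfloor n/n_1\rfloor}$ for every $\mu$.
\item There are at most $n^h$ sectors. If $\lambda$ is a constituent of $\mu$, then $[\mu:\lambda]\le q$ and $D_\lambda\le D_\mu\le n^hD_\lambda$.
\item If $k$ is less than every $D_\mu>1$, in particular if $k\le n-2$, then $\cG_n$ and $\cU_n$ have the same fixed vectors in $W^{k,k}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $n\ge\max\{2r,q+1,5\}$. The irreducible representations of $S_n$ of dimension less than $n-1$ are the trivial and sign representations, and the latter does not occur in $W$. So if $D_\mu<n-1$, then $S_n$ acts trivially on $M_\mu$. The algebras $\cB_e$ then all have the same image in $\End(M_\mu)$. Two of them commute, and together they generate $\cB_n$, so $D_\mu=1$. Such a sector is determined by its restriction to $\cB_{[r]}$. Restriction is therefore injective on one-dimensional sectors, and their number is eventually constant.

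(2) Suppose that $\cB_{n_1}$ has a one-dimensional sector $\omega$. By (1), it extends to every $\cB_n$. Let $F_n\ne0$ be the subspace of $W$ on which $\cB_n$ acts by $\omega$. It consists of symmetric tensors and lies in $F_{n_1}\otimes\cH^{\otimes(n-n_1)}$. Hence the ideal generated by the forms annihilating $F_{n_1}$ is proper in every degree. By the Nullstellensatz, there is a unit vector $\xi$ with $\xi^{\otimes n_1}\in F_{n_1}$.

Then $\xi^{\otimes n}$ is an eigenvector of every gate, so $(\xi\xi^*)^{\otimes n}\in V^n$ for all $n\geq n_1$. It follows that $\xi\xi^*\in V$. The set $\C^*G_\C$ is constructible, so its Euclidean closure contains $V$. By the polar decomposition of $G_\C$, the matrix $\xi\xi^*$ is a limit of scalar multiples of matrices $g\exp(-Q)$, with $g\in G$ and $Q$ a charge. Eventually their largest singular value is simple, so $G$ has a vacuum.

Thus, if there is no vacuum, all sectors of $\cB_{n_1}$ have dimension at least $2$. Restricting $M_\mu$ to the tensor product of $\lfloor n/n_1\rfloor$ copies of $\cB_{n_1}$ proves the bound.

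(3) The number of sectors is at most $\dim V^n\le(n+1)^{q^2}$. The number $[\mu:\lambda]$ is the multiplicity of the $G$-module $\mu$ in $\lambda\otimes\cH$, and also that of $\lambda$ in $\mu\otimes\overline\cH$. Comparing dimensions in both gives $[\mu:\lambda]\le q$.

By Hilbert's finiteness theorem and Weyl's polarization theorem \cite{Wey}, the polynomial $G$-invariants of $n$ matrices under conjugation are generated in degrees at most $s$, with $s$ independent of $n$. Taking multilinear parts shows that $\cB_n$ is spanned by tensor products of invariant operators on disjoint sets of at most $s$ sites. Hence $\cB_n=\sum_A\cB_A\cB_{[n-1]}$, where $n\in A$ and $|A|\le s$. Therefore $M_\mu=\sum_A\cB_AM_\lambda$, and $D_\mu\le q^{2s}n^sD_\lambda$.

(4) If a leg space has a nonzero $\cS_n$-fixed vector, then in each sector the numbers of kets and bras are congruent modulo $D_\mu$. Under the hypothesis, they are equal whenever $D_\mu>1$. So $\cU_n$ acts on the $\cS_n$-fixed vectors by a product of integer powers of one-dimensional sectors. These sectors remain distinct on $\cB_{[r]}$, so the product is trivial on $\cU_{[r]}$ only if all the exponents vanish.
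\end{proof}

\subsection{Removing one site}

We use the induction of Carlen, Carvalho and Loss \cite{CCL}, which was applied to circuits without symmetry in \cite{HH}.

\begin{lem}\label{lem:rec}
Let $1\le k\le\infty$. Then $\Delta_k(n)>0$. If $v$ is a unit vector in $W^{k,k}$, or in any representation when $k=\infty$, then
\[
\langle Hv,v\rangle\ge\Delta_k(n-1)\Big(1-\frac1n\sum_{i=1}^n\|P^\hi v\|^2\Big).
\]
\end{lem}

\begin{proof}
The inequality holds because $H=\frac1n\sum_iH_\hi$ and $H_\hi\ge\Delta_k(n-1)(1-P^\hi)$.

The finite products of gates form a dense analytic subgroup of $\cG_n$, which must contain the commutator subgroup $\cS_n$. Its image in the torus $\cU_n/\cS_n$ is compact, so it is all of $\cG_n$. By Baire's theorem and compactness, there is $L=L(n)$ such that every element is a product of $L$ gates. A unit vector $v$ in a nontrivial irreducible representation is moved a distance at least $1$ by some element. Hence $\|(1-P^e)v\|\ge1/(2L)$ for some $e$, and $\Delta_\infty(n)>0$.
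\end{proof}

\section{Decompositions of varieties and low moments}\label{sec:low}

\subsection{The first moment}

We identify symmetric tensors with homogeneous polynomials, so that $\|z^\alpha\|^2=\alpha!/|\alpha|!$. The following form of the Arveson--Douglas conjecture is \cite[Theorem A]{DFT}, and is also proved in \cite{BD}.

\begin{thm}[Bruce--Dor-On, Ding--Fang--Tang]\label{thm:AD}
Let $I$ be a homogeneous ideal of $\C[z_1,\dots,z_d]$, and let $P_I$ be the orthogonal projection onto $I$ in each degree. There is a constant $C_I$ such that $\|P_I(z_jf)\|^2\le C_I\|f\|^2/n$ for every $j$ and every $f\perp I$ that is homogeneous of degree $n-1$.
\end{thm}

\begin{lem}\label{lem:first}
On $W^{1,1}$ we have $\|(p^\hi-p)(p^\hj-p)\|\le C/n$ for $i\ne j$.
\end{lem}

\begin{proof}
We may take $i=n$. Let $I$ be the ideal whose orthogonal complement is $\bigoplus_n V^n$. Let $u=\sum_af_a\otimes z_a$ be a unit vector in the range of $Q=p^\hi-p$, so that $f_a\in V^{n-1}$ and $u\perp V^n$. Its symmetrization is $\sum z_af_a=\sum P_I(z_af_a)$, which has squared norm at most $C/n$.

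Let $s$ be the transposition of the sites $i$ and $j$. Since $u$ is symmetric in the first $n-1$ sites, the same squared norm equals $(1+(n-1)\langle su,u\rangle)/n$. Hence $\|QsQ\|\le C/n$. Finally, $QsQ=(p^\hi-p)(p^\hj-p)s$.
\end{proof}

\subsection{From the components to the union}

The \emph{level} of an irreducible representation of $\cG_n$ is the least $l$, if there is one, such that it occurs in $W^{l,l}$. In the next result, the constant of Lemma \ref{lem:first} enters only the error term. This is why we obtain exact exponents.

\begin{prop}\label{prop:low}
In an irreducible representation of level $l$, where $2\le l\le3n^{1/4}$, we have
\[
\sum_iP^\hi\le\begin{cases}2+Cn^{-1/2}&\text{if $l=2$ and $G$ has a vacuum,}\\ 1+Cn^{-1/2}&\text{otherwise.}\end{cases}
\]
\end{prop}

\begin{proof}
Realize the representation on a subspace $\mathcal R$ of a leg space with $l$ kets and $l$ bras. By Lemma \ref{lem:sectors}(4), $P^\hi=\Pi^\hi$. Each $p_{ab}$ is an intertwiner whose range involves only levels below $l$, so it vanishes on $\mathcal R$. In particular, no one-dimensional sector occurs both as a ket and as a bra. Moreover,
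\begin{equation}\label{eq:Q}
p^\hi_\sigma v=Q^i_\sigma v\quad(v\in\mathcal R),\qquad\text{where }Q_\sigma^i=\prod_a\big(p^\hi_{a\sigma(a)}-p_{a\sigma(a)}\big).
\end{equation}

We claim that for $i\ne j$ and all $\sigma,\tau$,
\begin{equation}\label{eq:angle}
\|Q^i_\sigma p^\hj_\tau\|\le(C/n)^{l/2}.
\end{equation}
The edges of the matchings $\sigma$ and $\tau$ divide the legs into cycles, and the operator is a tensor product over these cycles. So it suffices to obtain the bound $(C/n)^{s/2}$ for a single cycle with $s$ kets and $s$ bras. If $s=1$, Lemma \ref{lem:first} gives the better bound $C/n$.

Let $s\ge2$, and put $B=[n]\setminus\{i,j\}$. Since $Q^i_\sigma\le p^\hi_\sigma$, it suffices to estimate $p^\hi_\sigma p^\hj_\tau=p^\hi_\sigma(p^B_\sigma p^B_\tau)p^\hj_\tau$. On a $B$-block, $p^B_\sigma p^B_\tau$ vanishes unless all $2s$ legs lie in the same sector $\lambda$, and then it has norm $D_\lambda^{1-s}$. Hence the blocks with $D_\lambda>1$ together contribute at most $(n-3)^{1-s}\le(C/n)^{s/2}$.

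The number of one-dimensional sectors is bounded. Fix one of them, $\omega$, and use Lemma \ref{lem:sectors}(1) to regard it as a sector of $\cB_A$ for each $A\supseteq B$. Let $Z^A\in\cB_A$ be its central projection, acting on a single leg. We must estimate $p^\hi_\sigma(Z^B)^{\otimes2s}p^\hj_\tau$. On an edge $(a,b)$ of $\sigma$ we have
\begin{equation}\label{eq:edge}
p^\hi_{ab}(Z^B\otimes Z^B)=Z^\hi\otimes Z^\hi+R,\qquad\|R\|^2\le q/(n-2).
\end{equation}
Indeed, consider an $\hi$-block $M_\lambda\otimes\overline M_\lambda$. If $D_\lambda=1$, the left side is $1$ for $\lambda=\omega$ and $0$ otherwise. If $D_\lambda>1$, its squared norm is $[\lambda:\omega]/D_\lambda$. The adjoint formula, with $j$ in place of $i$, holds on the edges of $\tau$.

Expanding by \eqref{eq:edge} produces $4^s$ terms. By the symmetry between kets and bras, we may suppose that no bra is in the sector $\omega$ of $\cB_n$. Fix a term and a bra $\overline M_\nu$. Either one of the two edges at this bra carries a remainder $R$, or the bra splits off as a tensor factor on which the term acts as $Z^\hi Z^\hj$. On $M_\omega\otimes\overline M_\nu$ we have $p=0$ and $p^\hi=1\otimes Z^\hi$, so this factor has norm at most $C/n$ by Lemma \ref{lem:first}. Different bras lie on different edges. Thus each bra contributes a factor of at most $(C/n)^{1/2}$, and \eqref{eq:angle} follows.

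Now let $x\in P^\hi\mathcal R$ and $y\in P^\hj\mathcal R$ be unit vectors, and decompose them by Lemma \ref{lem:closed}. Applying \eqref{eq:Q} to $y$ gives
\[
|\langle x,y\rangle|=\Big|\sum_{\sigma,\tau}\langle x_\sigma,Q^i_\sigma p^\hj_\tau y_\tau\rangle\Big|\le3^l\,l!\,\max_{\sigma,\tau}\|Q^i_\sigma p^\hj_\tau\|\le(Cl^2/n)^{l/2}.
\]
For $3\le l\le3n^{1/4}$, this is at most $2^{3-l}(Cl^2/n)^{3/2}\le C'n^{-3/2}$. For $l=2$ without a vacuum, the maximum is at most $C/n^2$: when $\sigma=\tau$ there are two cycles with $s=1$, and when $\sigma\ne\tau$ the bound $D_\lambda^{-1}$ is exponentially small by Lemma \ref{lem:sectors}(2). In both cases, Lemma \ref{lem:orth} gives the result.

Finally, let $l=2$ with a vacuum. On an $\hi$-block the two projections $p^\hi_\sigma$ have rank at most one. Either they coincide, or their product has norm at most $1/(n-2)$. Hence $P^\hi\le(1+C/n)\sum_\sigma p^\hi_\sigma$. For each $\sigma$ we have $\|Q^i_\sigma Q^j_\sigma\|\le C/n^2$, so $\sum_iQ^i_\sigma\le1+C/n$. By \eqref{eq:Q}, $\sum_iP^\hi\le2+C/n$ on $\mathcal R$.
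\end{proof}

\subsection{A slow vector}

The exceptional case is caused by two particles that rarely meet the same gate. Compare the bottleneck found for qubits in \cite{Yad}.

\begin{prop}\label{prop:upper}
We have $\Delta_1(n)\le C/n$. If $G$ has a vacuum, then $\Delta_2(n)\le C/n^2$.
\end{prop}

\begin{proof}
A traceless operator on one site is fixed by all but a fraction $r/n$ of the groups $\cU_e$. Its symmetrization carries only a fraction $1/n$ of its squared norm. This gives the first bound.

For the second, shift and scale a charge so that its least eigenvalue is $0$, with eigenspace spanned by a unit vector $\xi$, and its next eigenvalue is $1$. Let $\eta,\eta'$ run over an orthonormal basis of the second eigenspace. Write $\eta_x$ for $\xi^{\otimes n}$ with the factor at $x$ replaced by $\eta$, and define $\eta_x\eta'_y$ similarly. Put
\[
\psi=\sum_{x\ne y}\sum_{\eta,\eta'}\eta_x\eta'_y\otimes\xi^{\otimes n}\otimes\overline{\eta_x}\otimes\overline{\eta'_y}.
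\]
The group $\cU_e$ commutes with the projections onto total charge $0$ and total charge $1$ on $e$. It therefore fixes the sum of the terms with $\{x,y\}\not\subseteq e$. Hence $\|(1-P^e)\psi\|^2\le Cn^{-2}\|\psi\|^2$.

Each $p_\sigma$ pairs the ket $\xi^{\otimes n}$ with a bra, so $\|p_\sigma\psi\|$ is at most the norm obtained by symmetrizing that bra. The reduced state of either bra is maximally mixed on the span of the $\eta_x$. Thus $\|p_\sigma\psi\|^2\le\|\psi\|^2/n$, and Lemma \ref{lem:closed} gives $\|\Pi\psi\|^2\le18\|\psi\|^2/n$. Now use $\psi-\Pi\psi$ as a test vector.
\end{proof}

\section{Casimir operators and high moments}\label{sec:high}

\subsection{Concentration of a Casimir operator}

We first record the usual passage from a gap to a relative error, as in \cite{BHH}.

\begin{lem}\label{lem:mix}
Let $\pi$ be a representation of $\cG_n$ with $\pi\otimes\overline\pi\subseteq W^{k,k}$, and let $f$ be a linear combination of its matrix coefficients. Then
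\[
\Big|\mathbb E|f(U_t)|^2-\int_{\cG_n}|f|^2\Big|\le(\dim\pi)^4(1-\Delta_k(n))^t\int_{\cG_n}|f|^2 .
\]
\end{lem}

\begin{proof}
On a translation invariant space of functions of dimension $N$, we have $\|\cdot\|_\infty\le\sqrt N\|\cdot\|_2$. Thus $u=|f|^2$ satisfies $\|u\|_2\le(\dim\pi)^2\int u$. It lies in the coefficient space of $\pi\otimes\overline\pi$, which has dimension at most $(\dim\pi)^4$. Each step of the walk contracts $u-\int u$ in $L^2$ by the factor $1-\Delta_k(n)$. Evaluate at the identity after $t$ steps.
\end{proof}

Let $\rho$ be an irreducible representation of $\cG_n$. Since $\cG_n$ is the product of $\cS_n$ and a central subgroup, $\rho|_{\cS_n}$ is a tensor product of irreducible representations $\rho_\mu$ of the groups $SU(M_\mu)$. We extend $d\rho$ complex linearly. If $\rho_\mu$ has highest weight $\gamma_1\ge\dots\ge\gamma_{D_\mu}$, with mean $\bar\gamma$, then its Casimir eigenvalue for the Hilbert--Schmidt inner product is
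\begin{equation}\label{eq:cas}
K_\mu=\sum_j(\gamma_j-\bar\gamma)^2+\sum_{j<k}(\gamma_j-\gamma_k).
\end{equation}
Put $w_\mu=K_\mu D_\mu/(D_\mu^2-1)$, with $w_\mu=0$ if $D_\mu=1$.

\begin{lem}\label{lem:cas}
Let $v$ be a unit vector in $\rho$ with $Hv=\delta v$, where $\delta\le\eps\Delta_4(n)$ and $\eps\le1/2$. Let $\Lambda$ be a set of sectors of $\cB_{n-1}$, each of dimension at least $d\ge2$, and put $\theta_\mu=\sum_{\lambda\in\Lambda}[\mu:\lambda]D_\lambda/D_\mu$. Let
\[
w=\sum w_\mu\theta_\mu,\qquad\zeta=\max(1-\theta_\mu),\qquad D=\sum D_\mu,
\]
all taken over the sectors with $w_\mu\theta_\mu>0$, which we assume to exist. Then for every $i$,
\[
\|P^\hi v\|^2\le CD^{72\eps}\Big(\frac1{d^2}+\frac\zeta d+\frac\zeta w\Big).
\]
\end{lem}

\begin{proof}
Let $\mathfrak s=\bigoplus_\mu\mathfrak s_\mu$, where $\mathfrak s_\mu=\mathfrak{sl}(M_\mu)$, and set $d\rho(X\otimes X')=d\rho(X)d\rho(X')$. Let $(X_{\lambda a})_a$ be an orthonormal basis of the traceless self-adjoint operators on $M_\lambda$. Regard these as elements of $\cB_\hi$, and hence of $\mathfrak s$. Put
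\[
\Omega=\sum_{\lambda\in\Lambda}\frac{D_\lambda}{D_\lambda^2-1}\sum_aX_{\lambda a}\otimes X_{\lambda a},\qquad F=1-d\rho(\Omega)/w .
\]
Then $F=F^*$ and $P^\hi F=P^\hi$. Multiplying the two tensor factors of $\Omega$ gives the central projection $z\in\cB_\hi$ of $\Lambda$, whose normalized trace on $M_\mu$ is $\theta_\mu$. If $\tr$ is the normalized trace in $\rho$, it follows that $\tr d\rho(\Omega)=w$. We first show that
\begin{equation}\label{eq:var}
\tr F^2\le C(d^{-2}+\zeta/d+\zeta/w).
\end{equation}

The form $\beta(\Theta)=\tr(d\rho(\Theta)^*d\rho(\Theta))$ on $\mathfrak s\otimes\mathfrak s$ is $\cS_n$-invariant, and its trace on $\mathfrak s_\mu\otimes\mathfrak s_\nu$ is $K_\mu K_\nu$. The module $\Sym^2\mathfrak s$ is the sum of the irreducible modules $\mathfrak s_\mu\otimes\mathfrak s_\nu$, one for each pair of distinct sectors, and the modules $\Sym^2\mathfrak s_\mu$. For $D_\mu\ge4$, the latter splits into a trivial module, an adjoint module, and irreducible modules of dimensions $D_\mu^2(D_\mu\pm3)(D_\mu\mp1)/4$. The nontrivial summands are pairwise inequivalent. So $w^2\tr F^2$ is the sum of the values of $\beta$ on the nontrivial components of $\Omega$.

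The part of $\Omega$ in $\mathfrak s_\mu\otimes\mathfrak s_\nu$ has squared norm at most
\[
2\sum_{\lambda\in\Lambda}[\mu:\lambda][\nu:\lambda]\le2D_\mu D_\nu\theta_\mu\theta_\nu/d^2 .
\]
On an irreducible summand that is neither trivial nor adjoint, Schur's lemma shows that $\beta$ is a scalar of size at most $CK_\mu K_\nu/(D_\mu D_\nu)^2$. These summands therefore contribute at most $Cw^2/d^2$ in total.

For the adjoint summand, fix $\mu$ and write $N=D_\mu$ and $K=K_\mu$. Let $J:\Sym^2\mathfrak s_\mu\to\mathfrak s_\mu$ be multiplication followed by removal of the trace. Then $JJ^*=(N^2-4)/(2N)$, so the adjoint component of $\Omega$ is $2N(N^2-4)^{-1}J^*Z$. Here $Z=z|_{M_\mu}-\theta_\mu$ has squared Hilbert--Schmidt norm $N\theta_\mu(1-\theta_\mu)$. With $E_{jk}$ the matrix units and $Y_{jk}=d\rho_\mu(E_{jk}-\delta_{jk}/N)$, we have
\[
d\rho(J^*Z)=\frac12\sum_{j,k}Z_{jk}T_{jk},\qquad T_{jk}=\sum_l(Y_{jl}Y_{lk}+Y_{lk}Y_{jl}).
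\]
The self-adjoint block matrices $Y=(Y_{jk})$ and $T=(T_{jk})$ satisfy $T=2Y^2-NY$. The matrix $Y$ is half a difference of Casimir operators on $\overline M_\mu\otimes\rho_\mu$, and its eigenvalues are among the numbers $\gamma_j-\bar\gamma+N-j$. Hence $\|Y\|\le\sqrt K+N$, and
\[
\sum_{j,k}T_{jk}^*T_{jk}\le(2\|Y\|+N)^2\sum_{j,k}Y_{jk}^*Y_{jk}\le C(K+N^2)K .
\]
By Schur's lemma, $\beta(J^*Z)\le C\|Z\|_2^2(K+N^2)K/N^2$. So the adjoint component contributes at most $C\theta_\mu(1-\theta_\mu)(w_\mu^2/D_\mu+w_\mu)$. If $\theta_\mu>0$, then $1/D_\mu\le\theta_\mu/d$. Summing over $\mu$ proves \eqref{eq:var}.

Let $M$ be the sum of the $M_\mu$ with $w_\mu\theta_\mu>0$. The coordinates of $\rho(g)^{-1}F\rho(g)v$ are combinations of matrix coefficients of $M^{\otimes2}\otimes\overline M{}^{\otimes2}$, which has dimension $D^4$. Take $t=\lceil16\log D/\Delta_4(n)\rceil$. Jensen's inequality and Lemma \ref{lem:mix} give
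\[
(1-\delta)^{2t}\|Fv\|^2\le\mathbb E\|F\rho(U_t)v\|^2\le2\int_{\cG_n}\|F\rho(g)v\|^2\,dg=2\tr F^2 .
\]
Since $(1-\delta)^{-2t}\le\exp(4\delta t)\le D^{72\eps}$ and $\|P^\hi v\|\le\|Fv\|$, the lemma follows.
\end{proof}

\subsection{The gap in all representations}

\begin{prop}\label{prop:all}
There is $\eps>0$, depending only on $G$ and $r$, with the following property. If $v$ is a unit vector in a nontrivial irreducible representation $\rho$ of $\cG_n$, and $Hv=\delta v$ with $\delta\le\eps\Delta_4(n)$, then
\[
\sum_i\|P^\hi v\|^2\le1+Cn^{-1/2}.
\]
\end{prop}

\begin{proof}
Let $h$ be as in Lemma \ref{lem:sectors}, and take $\eps=1/(40000h)$. Normalize the highest weight of $\rho_\mu$ so that a median entry is $0$. Then $\rho_\mu$ is realized in the traceless tensors with $\sum_j|\gamma_j|$ legs $M_\mu$ or $\overline M_\mu$. By \eqref{eq:cas}, $K_\mu\ge\frac12D_\mu\sum_j|\gamma_j|$. Thus $\rho|_{\cS_n}$ is realized in a leg space $\cX$ with at most $2w_\mu$ legs in each sector $\mu$, and $p_{ab}v=0$ for all $a,b$. Call a leg \emph{large} if its dimension is at least $n^{40h}$. There are four cases.

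\emph{Case 1: some sector has $D_\mu\ge n^{20h}$ and $w_\mu\ge D_\mu^{1/4}$.} Apply Lemma \ref{lem:cas} to the set of constituents of $\mu$. We have $w\ge w_\mu$. By Lemma \ref{lem:sectors}(3), we may take $d=D_\mu^{1/2}$, and $D\le n^{2h}D_\mu\le D_\mu^2$. Hence $\|P^\hi v\|^2\le CD_\mu^{144\eps-1/4}\le Cn^{-2}$.

\emph{Case 2: Case 1 fails, and there are at least three large legs.} By the symmetry between kets and bras, we may suppose that two of them are kets, labelled $1$ and $2$, of dimensions $D_1\le D_2$. Call a leg a \emph{neighbour} of the ket $a$ if their sectors share a constituent. A neighbour has dimension between $n^{-h}D_a$ and $n^hD_a$. Since Case 1 fails, the number of neighbours is
\[
L_a\le2n^h(n^hD_a)^{1/4}\le D_a^{1/3}.
\]
In an $\hi$-block, the ket $a$ lies in a sector $\lambda$ that contains at most $L_a<D_\lambda$ legs. The $SU(M_\lambda)$-fixed vectors are therefore spanned by pairings of kets with bras. So every $\cS_\hi$-fixed vector lies in the sum of the ranges of the projections
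\[
p^\hi_{\mathbf b}=p^\hi_{1b_1}p^\hi_{2b_2},
\]
where $\mathbf b=(b_1,b_2)$ is a pair of distinct bras and $b_a$ is a neighbour of $a$.

For any $i,j$, put $B=[n]\setminus\{i,j\}$. If $b\ne b'$, then $p^B_{ab}p^B_{ab'}$ has norm $0$ or $1/D_\lambda$ on a $B$-block in which the ket $a$ is $M_\lambda$. Hence $\|p^\hi_{\mathbf b}p^\hj_{\mathbf b'}\|\le n^{2h}/D_a$ whenever $b_a\ne b_a'$, and
\[
\sum_{\mathbf b'\ne\mathbf b}\|p^\hi_{\mathbf b}p^\hj_{\mathbf b'}\|\le n^{2h}\Big(\frac{L_1}{D_1}+\frac{L_1L_2}{D_2}\Big)\le n^{-2}.
\]
Let $Q^i_{\mathbf b}=\prod_{a=1}^2(p^\hi_{ab_a}-p_{ab_a})\le p^\hi_{\mathbf b}$. Then $p^\hi_{\mathbf b}v=Q^i_{\mathbf b}v$, and Lemma \ref{lem:first} gives $\|Q^i_{\mathbf b}Q^j_{\mathbf b}\|\le C/n^2$ for $i\ne j$. Two applications of Lemma \ref{lem:orth} yield
\[
\sum_i\|P^\hi v\|^2\le(1-n^{-2})^{-1}\sum_{i,\mathbf b}\|Q^i_{\mathbf b}v\|^2\le1+C/n .
\]

\emph{Case 3: there are at most two large legs, and more than $3n^{1/4}$ legs in all.} For one of the numbers $u=n^{40h},n^{41h},n^{42h}$, no leg has dimension in $(u,n^hu]$. Apply Lemma \ref{lem:cas} with $\Lambda=\{\lambda:1<D_\lambda\le u\}$ and $d=n-2$. If $D_\mu>n^hu$, then $\theta_\mu=0$. If $1<D_\mu\le u$, then $1-\theta_\mu\le C/n$, because the one-dimensional constituents have bounded total multiplicity. Thus $\zeta\le C/n$, $w\ge n^{1/4}$ and $D\le n^{43h}$. It follows that $\|P^\hi v\|^2\le Cn^{1/10-5/4}\le1/n$.

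\emph{Case 4: there are at most $3n^{1/4}$ legs.} As a representation of $\cG_n$, $\rho$ is contained in $\cX\otimes\chi$ for some character $\chi$. We may suppose that $P^\hi\ne0$ for some $i$. Then some $\hi$-block of $\cX$ contains a nonzero vector on which $\cG_\hi$ acts by $\overline\chi$. This vector is fixed by $\cS_\hi$. As in Lemma \ref{lem:sectors}(4), every sector of dimension greater than one has equally many kets and bras in this block. So $\cU_\hi$ acts on the vector by the product $\chi'$ of the one-dimensional legs of the block.

Extend $\chi'$ to $\cU_n$ by Lemma \ref{lem:sectors}(1). The character $\chi\chi'$ is trivial on one group $\cU_e$. These groups are conjugate in $\cG_n$, so $\chi=\overline{\chi'}$ on $\cG_n$. Now $\cX\otimes\overline{\chi'}$ is a leg space with equally many kets and bras, at most $3n^{1/4}$ of each. Hence $\rho$ has level at most $3n^{1/4}$. Its level exceeds $4$, because $\delta<\Delta_4(n)$. Proposition \ref{prop:low} finishes the proof.
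\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a closed subgroup of $U(q)$, and let $r$ be admissible.
\begin{enumerate}
\item There is a real number $m\ge1$ such that $\Delta_1(n)\ge cn^{-m}$.
\item For any such $m$, let $\kappa=\max\{m,2\}$ if $G$ has a vacuum, and let $\kappa=m$ otherwise. Then $\Delta_\infty(n)\ge c'n^{-\kappa}$.
\item If $\Delta_1(n)\asymp n^{-m}$, then $\Delta_k(n)\asymp n^{-\kappa}$ uniformly for $2\le k\le\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemmas \ref{lem:first} and \ref{lem:orth}, $\sum_i(p^\hi-p)\le C$. Lemma \ref{lem:rec} then gives $\Delta_1(n)\ge(1-C/n)\Delta_1(n-1)$, which proves (1).

For (2), consider the inequality
\begin{equation}\label{eq:step}
\Delta_k(n)\ge\min\Big\{cn^{-\kappa},\ \Big(1-\frac\kappa n-\frac C{n^{3/2}}\Big)\Delta_k(n-1)\Big\}.
\end{equation}
If it holds for all large $n$, then the positive numbers $a_n=n^\kappa\Delta_k(n)$ satisfy $a_n\ge\min\{c,(1-C'n^{-3/2})a_{n-1}\}$, so they are bounded away from zero.

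For $k=4$, \eqref{eq:step} follows from the hypothesis on $\Delta_1$ at level $1$, and from Proposition \ref{prop:low} and Lemma \ref{lem:rec} at levels $2$, $3$ and $4$. Hence $\Delta_4(n)\ge cn^{-\kappa}$. Proposition \ref{prop:all} and Lemma \ref{lem:rec} now give \eqref{eq:step} for $k=\infty$. This proves (2), and (3) follows from (2) and Proposition \ref{prop:upper}.
\end{proof}

\section{Applications}\label{sec:app}

We begin with the formation of designs. Let $\Phi_t(X)=\mathbb E\,U_t^{\otimes k}X(U_t^*)^{\otimes k}$, and let $\Phi$ be the same average over Haar measure on $\cG_n$.

\begin{thm}\label{thm:design}
Let $G$, $r$ and $\kappa$ be as in Theorem \ref{thm:main}. If $k\ge1$, $0<\eps<1$ and $t\ge Cn^\kappa(nk+\log(1/\eps))$, then
\[
(1-\eps)\Phi\le\Phi_t\le(1+\eps)\Phi
\]
in the completely positive order. The map $\Phi$ equals the Haar average over all of $\cU_n$ when $k\le n-2$, and also when $G$ has no vacuum and $k<2^{\lfloor n/n_1\rfloor}$.
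\end{thm}

\begin{proof}
The quadratic form of the Choi matrix of $\Phi_t$ takes the values $\mathbb E|f(U_t)|^2$, where $f(U)$ is a linear function of $U^{\otimes k}$. Apply Lemma \ref{lem:mix} with $\pi=W^{\otimes k}$, and then Lemma \ref{lem:sectors}(4).
\end{proof}

\begin{rem}
Suppose instead that $e$ is drawn uniformly from a family $\mathcal E$ of $r$-sets forming a connected hypergraph on $[n]$. By moving sites with transpositions, any gate can be written as a product of at most $Cn$ gates supported on members of $\mathcal E$. Hence $\|(1-P^e)v\|\le Cn\max_{f\in\mathcal E}\|(1-P^f)v\|$, and the gap is at least $cn^{-\kappa-2}/|\mathcal E|$. So designs form in polynomial time in every connected geometry.
\end{rem}

\begin{thm}\label{thm:examples}
Let $r$ be admissible. The following hold uniformly for $2\le k\le\infty$.
\begin{enumerate}
\item If $V$ is a linear subspace, then $\Delta_k(n)\asymp n^{-2}$ when $G$ has a vacuum, and $\Delta_k(n)\asymp n^{-1}$ otherwise. In particular, $\Delta_k(n)\asymp n^{-2}$ for $G=SU(q)$ and $r\ge3$.
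\item If $G$ is finite, then $\Delta_k(n)\asymp n^{-1}$.
\item If $m\ge2$ is an integer and $G=\{\operatorname{diag}(1,u^m,u^{m+1}):|u|=1\}$, then $\Delta_k(n)\asymp n^{-m}$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to find the order of $\Delta_1$.

(1) Split each site as $V\oplus V^\perp$. The operator $\sum_ip^\hi$ vanishes where two or more sites lie in $V^\perp$, and is at most $1$ where exactly one does. On $V^{\otimes n}$ it is the sum of the symmetrizers of the sets $\hi$. This is a central element of $\C[S_n]$. It equals $n/(n-1)$ in the standard representation, and $0$ in the other nontrivial irreducible representations. Lemma \ref{lem:rec} gives $\Delta_1(n)\ge\frac{n-2}{n-1}\Delta_1(n-1)$, so $\Delta_1(n)\asymp1/n$. This argument applies to every $r\ge2$, since the kernel of $H$ is then $\Sym^nV$. For $SU(q)$ we have $V=\End(\cH)$, and there is a vacuum.

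(2) There is no vacuum, and $V$ is a finite union of lines $V_\alpha$. Let $p_\alpha^A$ project each site of $A$ onto $V_\alpha$. There is $\gamma<1$ with $\|p^A_\alpha p^B_\beta\|\le\gamma^{|A\cap B|}$ for $\alpha\ne\beta$. By Lemma \ref{lem:orth}, $p^A=\sum_\alpha p^A_\alpha+O(\gamma^{|A|})$. Since $p_\alpha^\hi p_\alpha^\hj=p_\alpha^{[n]}$ for $i\neq j$, we get $p^\hi p^\hj=p+O(\gamma^n)$. Thus $\sum_i(p^\hi-p)\le1+O(n\gamma^n)$, and $\Delta_1(n)\asymp1/n$.

(3) Inside the space $\mathcal D$ of diagonal matrices, $V$ is the hypersurface defined by the irreducible polynomial $\varphi=z_1^{m+1}-z_0z_2^m$. The operator $H$ preserves $\Sym^n\mathcal D$, and it dominates the corresponding operator for the full diagonal torus. By (1), $H\ge c/n$ on the orthogonal complement of $\Sym^n\mathcal D$.

Write $S_f$ for multiplication by a polynomial $f$. For $\psi\in\Sym^n\mathcal D$, we have $\langle H\psi,\psi\rangle=\sum_j\|S_{\varphi_j}^*\psi\|^2$, where $(\varphi_j)$ is an orthonormal basis of the multiples of $\varphi$ of degree $r$. Admissibility forces $r\ge m+1$. Since $\sum_jS_{z_j}S_{z_j}^*=1$ in positive degrees, the sum is comparable to $\|S_\varphi^*\psi\|^2$. So it remains to show that the minimum of $\|\varphi f\|^2$, over unit vectors $f$ of degree $n-m-1$, has order $n^{-m}$.

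The choice $f=z_0^{n-m-1}$ gives $\binom n{m+1}^{-1}+\binom nm^{-1}$. For the lower bound, use the norm $\|f\|_*^2=(\deg f)!\,\|f\|^2$ and the Newman--Shapiro identity \cite{NS}. For $\varphi$ with real coefficients, it reads
\[
\|\varphi f\|_*^2=\sum_\alpha\frac1{\alpha!}\|(\partial^\alpha\varphi)(\partial)f\|_*^2 .
\]
The derivatives of $\varphi$ of order $m$ include nonzero multiples of $z_0$, $z_1$ and $z_2$. Hence $\|\varphi f\|_*^2\ge c\sum_j\|\partial_jf\|_*^2=c(n-m-1)\|f\|_*^2$. This says that $\|\varphi f\|^2\ge cn^{-m}$.
\end{proof}

Our last application is to lattices. Let the sites form the torus $(\mathbb Z/L)^d$, with $d$ fixed, and let $H_{\rm lat}=\sum_f(1-P^f)$, summed over the edges. Hearth, Flynn, Chandran and Laumann \cite{HFCL} showed that under a $U(1)$ symmetry the gap is $O(L^{-2})$. They conjectured that the diffusive modes giving this bound set the gap, in all spatial and qudit dimensions.

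\begin{thm}\label{thm:lattice}
Let $\cH=\C^2\otimes\C^s$ with $s\ge2$, let $G=U(1)$ act with charge $Q=\operatorname{diag}(1,-1)\otimes1$, and let $r=2$. Then the gap of $H_{\rm lat}$ on $W^{k,k}$ has order $L^{-2}$, uniformly in $k\ge1$.
\end{thm}

\begin{proof}
We first check that $r=2$ is admissible. Write $W=\bigoplus_uN_u$, where $u\in\{\pm1\}^n$ and each $N_u$ is a copy of $N=(\C^s)^{\otimes n}$. Let $\mathfrak l$ be the complexified Lie algebra of $\cG_n$. Two-site gates on the neutral qudits are universal, so $\mathfrak l\supseteq1\otimes\mathfrak{sl}(N)$. For each site $x$, it also contains $u_x\otimes Y$ for some nonzero traceless $Y$. Taking brackets gives $\mathfrak l\supseteq\bigoplus_u\mathfrak{sl}(N_u)$. Under this subalgebra, the off-diagonal blocks of $\End(W)$ are irreducible and have multiplicity one. The operator exchanging two charges lies in $\mathfrak l$. Hence $\mathfrak l$ contains the block from $N_u$ to $N_{u'}$ whenever $u\neq u'$ differ by a transposition. It follows that $\cG_n\supseteq\cS_n$, and $\cS_n$ spans $\cB_n$ because no sector is one-dimensional.

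Here $V=\operatorname{span}\{1,Q\}$ and there is no vacuum, so $\Delta_\infty(n)\ge c/n$ by Theorem \ref{thm:examples}(1). A gate on $\{x,y\}$ is a product of gates along a shortest path $\Gamma$ from $x$ to $y$, with each edge used at most twice. Therefore
\[
\|(1-P^{\{x,y\}})v\|^2\le16\,dL\sum_{f\in\Gamma}\|(1-P^f)v\|^2 .
\]
Choose $\{x,y\}$ and then $\Gamma$ uniformly at random. By symmetry, each edge is used with probability at most $L/n$. So $H\le CL^2H_{\rm lat}/n$, which gives the lower bound.

The upper bound is that of \cite{HFCL}. It follows by testing on $\sum_x\cos(2\pi x_1/L)Q_x\in W^{1,1}$, since a gate on $\{x,y\}$ fixes $Q_x+Q_y$.
\end{proof}

\begin{rem}
The absence of a vacuum matters in Theorem \ref{thm:lattice}. If $G$ has a vacuum and $r=2$ is admissible, the vector in Proposition \ref{prop:upper} shows that the gap of $H_{\rm lat}$ is $O(L^{-d})$ for $k\ge2$. This is smaller than the diffusive rate when $d\ge3$.
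\end{rem}

\begin{rem}
Theorem \ref{thm:AD} is used only through Lemma \ref{lem:first}. It is elementary when $V$ is a linear subspace, and for finite $G$ we proved the conclusion of the lemma directly. Thus parts (1) and (2) of Theorem \ref{thm:examples}, and Theorem \ref{thm:lattice}, do not depend on \cite{BD,DFT}.
\end{rem}

\end{document}
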